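\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{remar}[equation]{Remark}
\newenvironment{remark}{\begin{remar}\rm}{\end{remar}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\Co}{\mathcal{C}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Imag}{Im}
\newcommand{\bp}{\noindent{\sc Proof: }}
\newcommand{\eop}{\nopagebreak\hspace*{\fill}$\diamond$\medskip}

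\begin{document}
\title{On the locally flat approximation\\ of $2$--spheres in the $4$--sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a topological embedding of $S^2$ in $S^4$ that cannot be approximated by locally flat embeddings. It follows that the locally flat embeddings are nowhere dense among all the embeddings of $S^2$ in $S^4$.

The obstruction comes from a theorem on fundamental groups. Let $M$ be a connected sum of three lens spaces of orders at least $3$. We prove that the fundamental group of a topological homology cobordism from $M$ to itself, that induces the identity on $H_1(M)$, is never normally generated by one element. The proof is a parity count of abelian representations, in a finite-dimensional substitute for the space of flat connections that needs no smooth structure.

Our example contradicts a published statement of Liem and Venema on the homology classes of simply connected submanifolds of $S^4$.
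\end{abstract}

\section{Introduction}

\subsection{Short introduction}

The approximation problem asks whether a topological embedding of a manifold is a limit of well-behaved embeddings. The answer is positive for surfaces in $3$--manifolds by work of Bing, in codimension one and high dimensions by work of Ancel and Cannon, and in codimension at least three by work of Miller and Bryant. The book \cite{DV} gives an account of these results.

Codimension two is different. Giffen, Eaton, Pixley and Venema, and Matsumoto found wild embeddings that have no PL approximation, starting with a torus in dimension four. See \cite[Chapter 6]{DV} and \cite{Mat}. These examples use the fundamental group of the embedded manifold. In the other direction, Venema proved that a compact connected surface with non-empty boundary in a PL $4$--manifold can always be approximated by locally flat surfaces \cite{V1}, and that the same holds for codimension two cells in all dimensions \cite{V2}.

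The $2$--sphere falls under neither kind of result. Hayden and Piccirillo found $2$--spheres in $S^4$ that have no PL approximation \cite[Theorem C]{HP}. Examples in other $4$--manifolds follow from \cite{LL} and \cite{KR}. The obstructions used there depend on the smooth structure, and the spheres of \cite{HP} are themselves locally flat. To my knowledge, the topological question has remained open:
\begin{center}
\em Is every embedding of $S^2$ in $S^4$ a limit of locally flat embeddings?
\end{center}
We shall answer it in the negative.

\subsection{Some notation}

\begin{itemize}
\item Manifolds and embeddings are topological unless otherwise mentioned. Spaces of embeddings carry the topology of uniform convergence.
\item Homology coefficients are in $\ZZ$ by default, and $I=[0,1]$.
\item A {\em Mazur manifold\/} is a contractible smooth $4$--manifold obtained from $S^1\times B^3$ by attaching one $2$--handle.
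\item A {\em homology self-cobordism\/} of a closed oriented $3$--manifold $M$ is a compact oriented $4$--manifold $C$ with $\partial C=M\sqcup(-M)$, such that both inclusions of $M$ into $C$ are homology equivalences, and such that they induce the same map on $H_1$.
\item $\g=\mathfrak{su}(2)$ is equipped with the scalar product $\langle x,y\rangle=-\tr(xy)$.
\item The circle $T=\{\diag(\zeta,1);|\zeta|=1\}\subset U(2)$ acts by conjugation. Under this action, $\g=\RR\oplus\CC$ is the sum of the trivial representation and the standard one.
\end{itemize}

\subsection{Statement of the results}

\begin{theorem}
\label{thmmain}
There exist a compact smooth $4$--dimensional submanifold $W$ of $S^4$ and an embedding $f\colon S^2\to\Int(W)$ such that
\begin{itemize}
\item $f$ is locally flat outside two circles,
\item $f\colon S^2\to W$ is a homotopy equivalence,
\item no locally flat sphere in $\Int(W)$ represents a generator of $H_2(W)$.
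\end{itemize}
In particular, $f$ is not a limit of locally flat embeddings of $S^2$ in $S^4$.
\end{theorem}

Removing a point outside $W$ gives the same result in $\RR^4$. The phenomenon is in fact typical.

\begin{theorem}
\label{thmdense}
The locally flat embeddings form a nowhere dense subset of the space of embeddings of $S^2$ in $S^4$.
\end{theorem}

The proof also yields the following corollary on knots.

\begin{corollary}
\label{corknot}
There is a knot in the boundary of a smooth contractible $4$--manifold that bounds a smooth disk in a smooth homology ball, but that bounds no locally flat disk in any compact contractible $4$--manifold.
\end{corollary}

These three results will be deduced from the following one.

\begin{theorem}
\label{thmweight}
Let $M=L(p_1,q_1)\,\sharp\,L(p_2,q_2)\,\sharp\,L(p_3,q_3)$, where $p_1,p_2,p_3\geq 3$. Let $C$ be a homology self-cobordism of $M$. Then $\pi_1(C)$ is not the normal closure of one element.
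\end{theorem}

\subsection{On the ingredients of the proof}

The wild sphere is built with Giffen's shift-spinning, in the form of a swirl around the core of $S^1\times B^3$. This technique is explained in \cite{DV} and \cite{An}, and the way we use it is close to \cite{Mat}. Fibers of Brieskorn spheres were used to obstruct PL spines by Levine and Lidman \cite{LL}.

When $C=M\times I$, Theorem~\ref{thmweight} is a case of the Scott--Wiegold conjecture, that Howie proved with a degree argument on a product of conjugacy classes \cite{Ho}. We shall run a mod $2$ form of his argument on the space of representations of $\pi_1(C)$. This space may be very singular, and it must be given a virtual dimension.

For smooth manifolds, this is what the anti-self-duality equation does. Counting reducible solutions mod $2$ goes back to Donaldson and to Fintushel and Stern \cite{FS}, and instantons were used to produce representations of homology cobordism groups in \cite{Da,DISST}. We only need the zero energy case, where the Chern--Weil formula says that half of the flatness equations imply the other half. We shall prove a finite-dimensional version of this fact that holds for topological manifolds. Keeping a positive half of an isotropic system of equations is also the idea of the virtual class of Borisov and Joyce \cite{BJ}. No result of these papers is used.

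\subsection{On a statement of Liem and Venema}

According to a statement of Liem and Venema \cite{LV}, quoted in the introduction of \cite{HP}, every second homology class of a compact simply connected smooth $4$--dimensional submanifold of $S^4$ is represented by a locally flat sphere. The manifold $W$ of Theorem~\ref{thmmain} is a counterexample to this statement. I have not examined the proof in \cite{LV}, and I do not claim to know which step fails.

The disagreement does not involve the wild embedding. It only involves the definition of $W$ in Subsection~\ref{subsphere}, Proposition~\ref{propnosphere} and Theorem~\ref{thmweight}, whose proofs are given in full below.

\subsection{Organization of the article}

The article consists of two independent blocks.

In the first block, we construct $f$ and $W$ in Section~\ref{secwild}, and we deduce Theorems~\ref{thmmain} and \ref{thmdense} and Corollary~\ref{corknot} from Theorem~\ref{thmweight} in Section~\ref{secreduc}.

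The second block proves Theorem~\ref{thmweight}. Section~\ref{secrep} introduces the representations and computes some dimensions. The key Proposition~\ref{propiso} is proved in Section~\ref{secfields}. In Section~\ref{secchart}, it allows us to present the relevant representations as the zeros of a section of a vector bundle. The parity count is in Section~\ref{seccount}.

\section{Construction of the wild sphere}
\label{secwild}

\subsection{A wild disk in a Mazur manifold}

\begin{lemma}
\label{lemdisk}
Every smooth knot $k$ in the boundary of a Mazur manifold $Z$ bounds a properly embedded disk $D\subset Z$ that is locally flat outside one interior circle.
\end{lemma}
\bp
Write $S^1=\RR/\ZZ$. Let $c\subset S^1\times S^2$ be the attaching curve of the $2$--handle. Since $Z$ is contractible, $c$ can be oriented so that it projects to $S^1$ with degree one. After an isotopy in $\partial Z$, the knot $k$ lies in $S^1\times S^2$, outside the attaching region. Sliding $k$ over the handle is an isotopy in $\partial Z$ that changes the degree of $k$ by $\pm1$, with the sign of our choice. Thus we may assume that $k$ has degree one, too.

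Consider the diffeomorphism
$$\begin{array}{llll}\Psi\colon& S^1\times S^2\times[0,\infty)&\to& S^1\times(B^3\setminus\{0\})\\
&(\theta,v,u)&\mapsto&(\theta-u,e^{-u}v).\end{array}$$
For $\gamma=k$ or $c$, set
$$A_\gamma=\Psi(\gamma\times[0,\infty))\cup(S^1\times\{0\}).$$
We claim that $A_\gamma$ is an annulus with boundary $\gamma\cup(S^1\times\{0\})$.

Parametrize $\gamma$ as $\gamma(x)=(x+\varphi(x),v(x))$, for $x\in S^1$ and a smooth function $\varphi\colon S^1\to\RR$. The formulas
$$t=u-\varphi(x),\qquad y=x-t$$
define a diffeomorphism $(x,u)\mapsto(y,t)$ of $S^1\times\RR$. In the coordinates $(y,t)$, the region $\{u\geq0\}$ is bounded by an essential simple closed curve, and it contains all the points where $t$ is large. Therefore its union with $S^1\times\{t=\infty\}$ is a compact annulus. Now
$$\Psi(\gamma(x),u)=(y,e^{-u}v(x)),$$
and this point tends to $(y,0)$ uniformly when $t$ tends to $\infty$. We get a continuous bijection from the compact annulus to $A_\gamma$, and the claim follows.

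Since $k$ and $c$ are disjoint, $A_k\cap A_c=S^1\times\{0\}$. The union $D$ of $A_k$, $A_c$ and the core of the $2$--handle is the wanted disk.
\eop

\subsection{The sphere and its neighborhood}
\label{subsphere}

Akbulut and Kirby proved that the Brieskorn homology sphere $\Sigma=\Sigma(3,4,5)$ bounds a Mazur manifold $Z$ \cite{AK}. The double of a Mazur manifold is diffeomorphic to $S^4$ \cite{Maz}. Thus
$$S^4=Z\cup(\Sigma\times I)\cup Z',$$
where $Z'$ is a second copy of $Z$.

Let $k$ be a regular fiber of the Seifert fibration of $\Sigma$, let $N$ be a fibered tubular neighborhood of $k$, and let $E=\Sigma\setminus\Int(N)$. Let $D\subset Z$ be given by Lemma~\ref{lemdisk}, and let $D'$ be its copy in $Z'$. Set
$$S=D\cup(k\times I)\cup D',\qquad W=Z\cup(N\times I)\cup Z',$$
and round the corners of $W$. Then $S$ is a sphere in $\Int(W)$ that is locally flat outside two circles, and
$$\partial W=\partial(E\times I).$$
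The manifold $W$ is simply connected by the van Kampen theorem. The inclusions $D\subset Z$ and $k\subset N$ are homotopy equivalences, so that $S\subset W$ is a homology equivalence, and hence a homotopy equivalence. Let $f$ be a parametrization of $S$.

\section{From locally flat spheres to homology cobordisms}
\label{secreduc}

In this section, we assume Theorem~\ref{thmweight}.

\subsection{The obstruction}

\begin{proposition}
\label{propnosphere}
Let $W$ be any compact simply connected $4$--manifold with the homology of $S^2$, whose boundary is $\partial(E\times I)$. Then no locally flat sphere in $\Int(W)$ represents a generator of $H_2(W)$.
\end{proposition}
\bp
Assume that $S'$ is such a sphere. The group $H_1(\partial W)$ is the cokernel of the intersection form of $W$, and it maps onto $H_1(E\times I)=\ZZ$. Hence this form vanishes and $H_1(\partial W)=\ZZ$. A locally flat surface in a $4$--manifold has a normal bundle \cite[Section 9.3]{FQ}. Thus $S'$ has a neighborhood $S^2\times D^2$. Set
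$$W_0=W\setminus(S^2\times\Int(D^2)),\qquad V=W_0\cup_{S^2\times S^1}(B^3\times S^1).$$
Since $W$ is simply connected, $\pi_1(V)=\pi_1(W_0)$ is the normal closure of a meridian of $S'$.

The inclusion of $S'$ into $W$ is a homology equivalence. By excision and duality, $W_0$ is a homology cobordism between $S^2\times S^1$ and $\partial W$. Therefore $V$ has the homology of a circle, and $H_1(\partial W)\to H_1(V)$ is an isomorphism. The two inclusions of $E$ into $\partial W$ induce right inverses of the isomorphism $H_1(\partial W)\to H_1(E\times I)$. Hence the two inclusions of $E$ into $V$ are homology equivalences, and they induce the same map on $H_1$.

Glue a solid torus $U$ to $E$ so that its meridian is a Seifert fiber, and set $M=E\cup U$. The base of $E$ is a disk with three cone points. Two arcs separate these points from each other. The annuli above these arcs are completed to spheres by meridian disks of $U$, and these spheres split $M$ as a connected sum of three lens spaces of orders $3$, $4$ and $5$. Set
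$$C=V\cup_{\partial E\times I}(U\times I).$$
Then $\partial C=M\sqcup(-M)$. For $j=0,1$, excision gives
$$H_*(C,M\times\{j\})=H_*(V,E\times\{j\})=0.$$
Since $H_1(E)$ maps onto $H_1(M)$, the manifold $C$ is a homology self-cobordism of $M$. Since $\pi_1(\partial U)$ maps onto $\pi_1(U)$, the group $\pi_1(C)$ is a quotient of $\pi_1(V)$. It is therefore the normal closure of one element, and this contradicts Theorem~\ref{thmweight}.
\eop

\subsection{Proofs of the first three results}

\noindent{\sc Proof of Theorem~\ref{thmmain}: }
The first two properties were checked in Subsection~\ref{subsphere}, and the third one is Proposition~\ref{propnosphere}. Every map that is close enough to $f$ is homotopic to $f$ in $\Int(W)$, so that it cannot be a locally flat embedding.
\eop

\begin{remark}
The embedding $f$ has no PL approximation either, by the following argument of Fox and Milnor \cite{FM}. Let $S'$ be a PL sphere in $\Int(W)$. Let $B\subset\Int(W)$ be a regular neighborhood of a tree of $S'$ that contains all the vertices of $S'$. Then $S'\setminus\Int(B)$ is a locally flat disk in the ball $S^4\setminus\Int(B)$. Copy this disk into $B$ by a homeomorphism that is the identity on $\partial B$. The two disks form a locally flat sphere, that is homotopic to $S'$ in $W$.
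\end{remark}

\noindent{\sc Proof of Theorem~\ref{thmdense}: }
Let $b\subset\Sigma\times\{1/2\}$ be a smooth meridian disk of $k$ that is slightly larger than a meridian disk of $N$. Its boundary avoids $W$, and $b$ meets $S$ transversally at one point. Smooth $2$--disks in $S^4$ are unknotted. Hence there is a diffeomorphism from $S^4\setminus\partial b$ to $S^2\times\RR^2$ that maps $\Int(b)$ to a fiber $\{y_0\}\times\RR^2$. Let $q$ be the projection to $S^2$. There is a closed disk $D_0$ around $y_0$ such that $q$ maps $S\cap q^{-1}(D_0)$ homeomorphically onto $D_0$.

Let $\varepsilon>0$. Choose a homeomorphism $\psi$ of $S^2$ such that $\psi(S^2\setminus\Int(D_0))$ has diameter less than $\varepsilon$. Choose the parametrization $f$ of $S$ so that $\psi\circ q\circ f$ is the identity on $\psi(D_0)$. Then $\psi\circ q\circ f$ is $\varepsilon$--close to the identity everywhere. Apply $\psi$ to the first factor of $S^2\times\RR^2$ and contract the second factor. This gives an embedding $j\colon W\to S^2\times\RR^2$ such that $j\circ f$ is as close as we wish to the zero section.

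A locally flat embedding $f_0\colon S^2\to S^4$ extends to an embedding of $S^2\times\RR^2$. Thus $f_0$ is a limit of embeddings of the form $j'\circ f$, where $j'$ embeds $W$ into $S^4$ and $f$ parametrizes $S$. By Proposition~\ref{propnosphere}, none of these is in the closure of the locally flat embeddings. Hence this closure has empty interior.
\eop

\noindent{\sc Proof of Corollary~\ref{corknot}: }
Remove from $(\Sigma,k)$ a small ball that meets $k$ along an unknotted arc, and take the product with $I$. We get a smooth disk in a smooth homology ball, whose exterior is $E\times I$. Its boundary is a knot $J$ in $\Sigma\,\sharp\,(-\Sigma)$, and this $3$--manifold bounds the boundary connected sum of $Z$ and $-Z$.

Assume that $J$ bounds a locally flat disk in a compact contractible manifold. Attach a neighborhood of the product disk to this manifold, as a $2$--handle along $J$. The result satisfies the hypotheses of Proposition~\ref{propnosphere}, and the two disks form a locally flat sphere that generates its second homology. This is a contradiction.
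\eop

\section{On the representations of $\pi_1(C)$}
\label{secrep}

The rest of the article proves Theorem~\ref{thmweight}. We assume from now on that an element $w$ normally generates $\pi_1(C)$, and we look for a contradiction.

\subsection{Notation}

Remove from $C$ an open tubular neighborhood of a locally flat arc that joins the two boundary components. We obtain a manifold $X$ with connected boundary $Y=M\,\sharp\,(-M)$, with the real homology of a point, and with fundamental group $G=\pi_1(C)$.

The class $[w]$ generates $H_1(X)=\bigoplus_j\ZZ/p_j$. Hence the $p_j$ are pairwise coprime, and we number them so that $3\leq p_1<p_2<p_3$. Choose generators $a_1,a_2,a_3$ of the free factors of $\pi_1(M)$ so that
$$[w]=[a_1]+[a_2]+[a_3].$$
Let $a'_1,a'_2,a'_3$ be their copies in the second summand of $Y$. The group $\pi_1(Y)$ is the free product of the six finite cyclic groups generated by these elements, and $[a'_j]=[a_j]$ in $H_1(X)$. Set
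$$\theta_j=\frac{\pi}{p_j}\left\lfloor\frac{p_j}{p_1}\right\rfloor.$$
For the orders $(3,4,5)$, these angles are $\pi/3$, $\pi/4$ and $\pi/5$. In general, $\theta_1\leq\pi/3$, and $\theta_1/2<\theta_j<\theta_1$ for $j=2,3$. Therefore, for signs $\varepsilon_2$ and $\varepsilon_3$,
\begin{equation}
\label{eqsigns}
\sin(\theta_1+\varepsilon_2\theta_2+\varepsilon_3\theta_3)\ \ 
\begin{cases}<0&\text{if }\varepsilon_2=\varepsilon_3=-1,\\ >0&\text{in the three other cases.}\end{cases}
\end{equation}

Let $\eta\colon G\to U(1)$ be the character such that $\eta(a_j)=e^{2i\theta_j}$. Let $R$ be the compact space of the homomorphisms $\rho\colon G\to U(2)$ such that
\begin{itemize}
\item $\det\rho=\eta$,
\item $\rho(a_j)$ and $\rho(a'_j)$ are conjugate to $\diag(e^{2i\theta_j},1)$, for $j=1,2,3$.
\end{itemize}
The circle $T$ acts on $R$. Its fixed points are the diagonal representations. These factor through $H_1(X)$, so that there are exactly eight of them. They are indexed by $\varepsilon\in\{\pm1\}^3$, with
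$$\rho_\varepsilon(a_j)=\rho_\varepsilon(a'_j)=e^{i\theta_j}\diag(e^{i\varepsilon_j\theta_j},e^{-i\varepsilon_j\theta_j}).$$

\subsection{On the twisted intersection forms}

For $\rho\in R$, let $\g_\rho$ be the local system defined by $\Ad\rho$. The cup product and the scalar product of $\g$ define a symmetric form on $H^2(X,Y;\g_\rho)$. By Poincar\'e duality, its radical is the kernel of the map to $H^2(X;\g_\rho)$. Let $b^+(\rho)$ and $b^-(\rho)$ be its positive and negative indices, and let $\sign(\rho)=b^+(\rho)-b^-(\rho)$. The space of $1$--cocycles of a group is denoted by $Z^1$.

\begin{lemma}
\label{lemdim}
For any $\rho\in R$,
$$\dim Z^1(G;\g_\rho)-b^+(\rho)=6-\frac{\sign(\rho)}{2}.$$
\end{lemma}
\bp
Set $h^n=\dim H^n(X;\g_\rho)$ and $y^n=\dim H^n(Y;\g_\rho)$. A cocycle of $\pi_1(Y)$ is an arbitrary collection of cocycles of its six free factors. On each factor, the cocycles are coboundaries, and they form a plane. Hence
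$$3-y^0+y^1=\dim Z^1(\pi_1(Y);\g_\rho)=12.$$
The exact sequence of the pair, with coefficients in $\g_\rho$, begins with
$$0\to H^0(X)\to H^0(Y)\to H^1(X,Y)\to H^1(X)\to H^1(Y)\to H^2(X,Y)\to H^2(X),$$
and its last map has rank $b^++b^-$. By duality, $H^1(X,Y)$ and $H^2(X,Y)$ have dimensions $h^3$ and $h^2$. Therefore
$$b^++b^-=(y^0-y^1)+(h^2-h^3)+(h^1-h^0).$$
The Euler characteristic of $X$ is one, so that $h^2-h^3=3+h^1-h^0$. We get $b^++b^-=2(h^1-h^0)-6$, and
$$\dim Z^1(G;\g_\rho)=3+h^1-h^0=6+\frac{b^++b^-}{2}.$$
\eop

\begin{lemma}
\label{lemsign}
For any $\varepsilon\in\{\pm1\}^3$, $\sign(\rho_\varepsilon)=0$.
\end{lemma}
\bp
We use the following standard fact. The signature of a closed oriented topological $4$--manifold, twisted by a character $\chi$ of finite order $n$, is its ordinary signature. Indeed, the difference defines a homomorphism from the oriented topological bordism group $\Omega_4(B\ZZ/n)$ to $\ZZ$ that vanishes on $\Omega_4$, and the quotient $\Omega_4(B\ZZ/n)/\Omega_4$ is a torsion group.

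Here $\g_{\rho_\varepsilon}=\RR\oplus\CC_\chi$ for a character $\chi$ of $H_1(C)$. The first summand does not contribute to the signature. The manifold $C$ is obtained from $X$ by attaching a $3$--handle, and the trace of this attachment has zero intersection form. Thus $X$ and $C$ have the same $\chi$--twisted signature, by Novikov additivity.

The restrictions of $\chi$ to the two copies of $M$ coincide. Hence $\chi$ extends to the closed manifold obtained from $C$ by identifying these copies. By Novikov additivity again, and by the above fact, the twisted signature of $C$ equals its ordinary signature, that is zero.
\eop

\section{On the curvature of almost flat fields}
\label{secfields}

\subsection{Fields on a simplicial model}

Compact manifolds have the homotopy type of finite complexes \cite{We}. Choose a finite simplicial pair $(K,K_0)$ that is homotopy equivalent to $(X,Y)$, and order its vertices. Let $z=\sum_\sigma z_\sigma\sigma$ be a simplicial $4$--chain, with boundary in $K_0$, that represents the fundamental class. Choose a base vertex in $K_0$, and a maximal tree of $K$ that contains a maximal tree of $K_0$. Then every oriented edge $ij$ defines an element $[ij]$ of $G$.

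A {\em field\/} is a family $g=(g_{ij})$ of elements of $U(2)$, indexed by the oriented edges, such that
$$g_{ji}=g_{ij}^{-1},\qquad \det g_{ij}=\eta([ij]),\qquad g_{ij}=1\text{ on the tree.}$$
We also set $g_{ii}=1$. The field is {\em flat\/} on a subcomplex if $g_{ij}g_{jk}g_{ki}=1$ for all the triangles of this subcomplex. The fields that are flat on $K$ are the representations of $G$ with determinant $\eta$.

Let $\CF$ be the set of the fields that are flat on $K_0$, and whose associated representation of $\pi_1(Y)$ maps $a_j$ and $a'_j$ to conjugates of $\diag(e^{2i\theta_j},1)$. It is a compact smooth manifold, diffeomorphic to the product of $(S^2)^6$ and a power of $SU(2)$. The space $R$ is the set of the flat fields of $\CF$. The action of $T$ on $\CF$ is {\em semifree\/}: it is free outside its fixed points, which are the diagonal fields.

A $\g$--valued $n$--cochain assigns an element $c_{i_0\dots i_n}$ of $\g$ to each simplex $i_0<\dots<i_n$. Let $\Co$ be the Euclidean space of the $2$--cochains that vanish on $K_0$. For any field $g$, set
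$$(\delta_gc)_{i_0\dots i_{n+1}}=\Ad(g_{i_0i_1})c_{i_1\dots i_{n+1}}+\sum_{m=1}^{n+1}(-1)^mc_{i_0\dots\widehat{i_m}\dots i_{n+1}},$$
and, for $c\in\Co$,
$$Q_g(c)=\sum_{\sigma=(i_0<\dots<i_4)}z_\sigma\,\langle c_{i_0i_1i_2},\Ad(g_{i_0i_2})c_{i_2i_3i_4}\rangle.$$
When $\rho$ is flat, $\delta_\rho$ is the coboundary with coefficients in $\g_\rho$. On the space $\CZ_\rho\subset\Co$ of relative cocycles, $Q_\rho$ is then the quadratic form of the cup product.

For $g\in\CF$ near $R$, define the {\em curvature\/} $r(g)\in\Co$ by
$$r(g)_{ijk}=\log(g_{ij}g_{jk}g_{ki})\qquad(i<j<k).$$
The map $r$ is smooth and $T$--equivariant, and its zero set is $R$.

\begin{lemma}
\label{lemdr}
At $\rho\in R$, the kernel of $dr_\rho$ is $Z^1(G;\g_\rho)$, and its image is the radical $\CZ^0_\rho$ of the restriction of $Q_\rho$ to $\CZ_\rho$.
\end{lemma}
\bp
Write the variations of a field as $\dot g_{ij}=b_{ij}g_{ij}$, for $i<j$. Every cocycle of $\pi_1(Y)$ restricts to a coboundary on each free factor, so that it is tangent to the product of the six conjugacy classes. Hence $T_\rho\CF$ is the space of the $1$--cochains $b$ that vanish on the tree, and such that $\delta_\rho b$ vanishes on $K_0$. Furthermore, $dr_\rho(b)=\delta_\rho b$. This gives the kernel.

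Any $1$--cochain can be made to vanish on the tree by adding a coboundary. Thus the image consists of the relative cocycles that are absolute coboundaries. By duality, they form the radical.
\eop

\subsection{The curvature is asymptotically isotropic}

\begin{proposition}
\label{propiso}
Let $(g_n)$ be a sequence of $\CF\setminus R$ that converges to $\rho\in R$. Assume that $r(g_n)/|r(g_n)|$ converges to $c\in\Co$. Then
$$\delta_\rho c=0\qquad\text{and}\qquad Q_\rho(c)=0.$$
\end{proposition}

We shall associate a connection over $K$ with every field near $R$, and we shall apply the Chern--Weil formula. Differential forms on $K$ are families of smooth forms on the simplices that agree on the common faces.

Let $(t_i)$ be the barycentric coordinates of a point $x\in K$. Set
$$u_i=\frac{t_i}{\left(\sum_jt_j^2\right)^{1/2}},\qquad\phi_i=u_i^2,$$
so that $\sum_i\phi_i=1$. Let $H_g(x)$ be the Hermitian operator on $\bigoplus_i\CC^2$ whose $(i,j)$ block is $u_iu_jg_{ij}$. This block is zero when $u_iu_j=0$. If $g$ is flat on a simplex that contains $x$, then $H_g(x)$ is a projection of rank two. Hence, when $g$ is near $R$, $H_g(x)$ has two eigenvalues near $1$, and its other eigenvalues are near $0$. Let $P_g(x)$ be the spectral projection associated with the first two. It is smooth in $(g,x)$ on each simplex. Its image is a rank two bundle over $K$, that we equip with the projection of the trivial connection. Let $F_g$ be the curvature of this connection.

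We shall use the Whitney map $\omega$ associated with the partition of unity $(\phi_i)$. It is a chain map from cochains to differential forms, also with flat coefficients, and it induces the de Rham isomorphism \cite{Wh}. For a $1$--cochain $b$ on a simplex, with $b_{ji}=-b_{ij}$ and $b_{ii}=0$,
$$\omega(b)=\sum_{i,j}b_{ij}\,\phi_i\,d\phi_j.$$

\begin{lemma}
\label{lemlocal}
If $g$ is flat on a simplex, then $F_g$ vanishes on this simplex. Under the hypotheses of Proposition~\ref{propiso}, $\delta_\rho c=0$, and
$$\lim_{n\to\infty}\frac{\tr(F_{g_n}\wedge F_{g_n})}{|r(g_n)|^2}=\tr(\omega(c)\wedge\omega(c))$$
uniformly on each simplex.
\end{lemma}
\bp
Work on a simplex whose first vertex is called $0$. Set $g'_{ij}=g_{0i}g_{ij}g_{j0}$. Replacing $g$ by $g'$ conjugates $H_g$ by a constant unitary operator, and it does not change $\tr(F_g\wedge F_g)$. We have $g'_{0j}=1$, and $g'_{ij}=\exp(r(g)_{0ij})$ for $0<i<j$.

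If $g$ is flat on the simplex, then $g'=1$. The column $e=(u_i\,\mathrm{Id})_i$ is then an orthonormal frame of our bundle, and $e^*de=\sum_iu_i\,du_i=0$. Thus the curvature vanishes.

Now take $g=g_n$ and $\epsilon=|r(g_n)|$. Then
$$g'_{ij}=1+\epsilon b_{ij}+o(\epsilon),$$
where $b_{0j}=0$, $b_{ij}=c_{0ij}$ for $0<i<j$, and $b_{ji}=-b_{ij}$. For any $i<j<k$,
$$\Ad(g_{0i})r(g)_{ijk}=\log(g'_{ij}g'_{jk}g'_{ki})=\epsilon(b_{ij}+b_{jk}-b_{ik})+o(\epsilon).$$
Divide by $\epsilon$ and take the limit. In the flat trivialization of $\g_\rho$ over the simplex, we find that $c=\delta b$. In particular, $c$ is a cocycle.

We have $H_{g'}=ee^*+\epsilon H_1+o(\epsilon)$, where the blocks of $H_1$ are the $u_iu_jb_{ij}$. All the error terms here are smooth functions on the simplex, and the estimates also hold for their derivatives. By antisymmetry, $e^*H_1e=0$. Hence the image of $P_{g'}$ has an orthonormal frame $e+\epsilon H_1e+o(\epsilon)$. The $i$-th block of $H_1e$ is $u_i\beta_i$, where $\beta_i=\sum_j\phi_jb_{ij}$ is skew-Hermitian. In this frame, the connection form is $\epsilon\alpha+o(\epsilon)$, with
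$$\alpha=e^*d(H_1e)+(H_1e)^*de=\sum_i\left(u_i\,d(u_i\beta_i)-u_i\beta_i\,du_i\right)=\sum_i\phi_i\,d\beta_i=\omega(b).$$
Therefore the curvature is $\epsilon\,d\omega(b)+o(\epsilon)=\epsilon\,\omega(c)+o(\epsilon)$.
\eop

\begin{lemma}
\label{lemcw}
If $g\in\CF$ is close enough to $\rho\in R$, then $\int_z\tr(F_g\wedge F_g)=0$.
\end{lemma}
\bp
Join $\rho$ to $g$ by a short smooth path $(g_\tau)_{\tau\in I}$ in the manifold $\CF$. The projections $P_{g_\tau}(x)$ define a bundle with connection over $K\times I$. Let $\mathbf F$ be its curvature. The form $\tr(\mathbf F\wedge\mathbf F)$ is closed. Since $F_\rho=0$, the Stokes formula gives
$$\int_z\tr(F_g\wedge F_g)=\pm\int_{\partial z\times I}\tr(\mathbf F\wedge\mathbf F).$$
All the $g_\tau$ are flat on $K_0$. Hence, over $K_0\times I$, the form $\mathbf F$ is divisible by $d\tau$, and $\mathbf F\wedge\mathbf F=0$.
\eop

\noindent{\sc Proof of Proposition~\ref{propiso}: }
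By Lemmas~\ref{lemlocal} and \ref{lemcw}, $c$ is a cocycle and $\int_z\tr(\omega(c)\wedge\omega(c))=0$. The closed form $\omega(c)$ vanishes on $K_0$, and it represents the class of $c$ in $H^2(K,K_0;\g_\rho)$. Since the de Rham isomorphism respects products, this integral is $-Q_\rho(c)$.
\eop

\section{Keeping half of the equations}
\label{secchart}

Set $R_0=\{\rho\in R;\sign(\rho)=0\}$. By Lemma~\ref{lemsign}, $R_0$ contains the eight $\rho_\varepsilon$. This section is devoted to the proof of the following proposition.

\begin{proposition}
\label{propchart}
The set $R_0$ is compact. There exist a $T$--invariant open subset $\CU$ of $\CF$, a smooth $T$--equivariant real vector bundle $\CE$ over $\CU$, and a smooth equivariant section $s$ of $\CE$, such that
\begin{enumerate}
\item $\dim\CU-\operatorname{rank}\CE=6$,
\item $s^{-1}(0)=R_0$,
\item at each $\rho_\varepsilon$, the fiber of $\CE$ is a sum of trivial and standard representations of $T$, and $ds$ induces an isomorphism between the $T$--invariant subspaces of the tangent space and of the fiber.
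\end{enumerate}
\end{proposition}

\subsection{On the index of a penalized form}

For $\lambda\geq0$ and $g\in\CF$, consider the following quadratic form on $\Co$:
$$Q_{g,\lambda}(c)=Q_g(c)-\lambda|\delta_gc|^2.$$
For $\rho\in R$, choose a decomposition
$$\CZ_\rho=\CZ^0_\rho\oplus\CZ^+_\rho\oplus\CZ^-_\rho,$$
where $Q_\rho$ is positive definite on $\CZ^+_\rho$ and negative definite on $\CZ^-_\rho$. The dimension of $\CZ^\pm_\rho$ is $b^\pm(\rho)$. Let $\nu(\rho)$ be the codimension of $\CZ^0_\rho\oplus\CZ^+_\rho$ in $\Co$.

\begin{lemma}
\label{lemindex}
The form $Q_{\rho,\lambda}$ has at most $\nu(\rho)$ negative eigenvalues, and it has exactly $\nu(\rho)$ of them when $\lambda$ is large. Furthermore,
\begin{equation}
\label{eqvdim}
\dim\CF-\dim\Co+\nu(\rho)=6-\frac{\sign(\rho)}{2},
\end{equation}
and $\sign$ is locally constant on $R$.
\end{lemma}
\bp
For any $\lambda$, the form is non-negative on $\CZ^0_\rho\oplus\CZ^+_\rho$. On the Euclidean orthogonal complement $\CZ_\rho^\perp$ of $\CZ_\rho$, the map $\delta_\rho$ is injective. Hence, when $\lambda$ is large, the form is negative definite on $\CZ^-_\rho\oplus\CZ_\rho^\perp$, whose dimension is $\nu(\rho)$. This proves the first assertion.

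By Lemma~\ref{lemdr},
$$\dim\CF=\dim Z^1(G;\g_\rho)+\dim\CZ^0_\rho,\qquad\dim\Co-\nu(\rho)=\dim\CZ^0_\rho+b^+(\rho).$$
Thus (\ref{eqvdim}) follows from Lemma~\ref{lemdim}.

For a fixed $\lambda$, the number of negative eigenvalues of $Q_{\rho,\lambda}$ is lower semicontinuous in $\rho$. So is its supremum $\nu(\rho)$ over $\lambda$. By (\ref{eqvdim}), the function $-\sign$ is lower semicontinuous. The same argument applies with $-z$ instead of $z$, and it shows that $\sign$ is lower semicontinuous, too.
\eop

\subsection{Proof of Proposition~\ref{propchart}}

By Lemma~\ref{lemindex}, $R_0$ is open and closed in $R$, and $\nu$ takes a constant value $\nu_0$ on it. The number of negative eigenvalues of $Q_{\rho,\lambda}$ is non-decreasing in $\lambda$. By compactness, we can fix $\lambda$ so that this number is $\nu_0$ for every $\rho\in R_0$.

Along $R_0$, the $\nu_0$ lowest eigenvalues are negative and the other ones are non-negative. Therefore these two groups of eigenvalues remain separated on an invariant open neighborhood $\CU$ of $R_0$. We choose $\CU$ so that $r$ is defined on it and $\CU\cap R=R_0$.

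For $g\in\CU$, let $\CN_g\subset\Co$ be the sum of the eigenspaces of the $\nu_0$ lowest eigenvalues of $Q_{g,\lambda}$. These spaces form a smooth equivariant bundle. Set
$$\CE_g=\Co/\CN_g,$$
and let $s(g)$ be the class of $r(g)$ in $\CE_g$. The first property follows from (\ref{eqvdim}).

We claim that the second property holds after shrinking $\CU$. Otherwise, there is a sequence $(g_n)$ that converges to some $\rho\in R_0$, such that $r(g_n)$ is a non-zero element of $\CN_{g_n}$. A subsequence of $r(g_n)/|r(g_n)|$ converges to a unit vector $c$ of $\CN_\rho$, and $Q_{\rho,\lambda}(c)<0$. But $Q_{\rho,\lambda}(c)=0$ by Proposition~\ref{propiso}. This proves the claim.

Finally, let $\rho=\rho_\varepsilon$. The representation $\CE_\rho$ is a quotient of a sum of copies of $\g$, so that it has the announced form. Choose $\CZ^+_\rho$ to be $T$--invariant. The form $Q_{\rho,\lambda}$ is non-negative on $\CZ^0_\rho\oplus\CZ^+_\rho$ and negative definite on $\CN_\rho$. These subspaces have complementary dimensions. Hence $\CZ^0_\rho\oplus\CZ^+_\rho$ maps isomorphically onto $\CE_\rho$. By Lemma~\ref{lemdr},
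$$\ker(ds_\rho)=Z^1(G;\g_\rho),\qquad\operatorname{coker}(ds_\rho)\cong\CZ^+_\rho.$$
The $T$--invariant cochains are those with values in the trivial local system $\RR\subset\g_\rho$. Thus the invariant part of the kernel is $\operatorname{Hom}(G,\RR)=0$, and the invariant part of the cokernel embeds into $H^2(X,Y;\RR)=0$. This proves the third property.
\eop

\section{Counting the diagonal representations}
\label{seccount}

\subsection{An independent lemma}

\begin{lemma}
\label{lemparity}
Let $T$ act smoothly and semifreely on a manifold $\CU$. Let $\CE$ be an equivariant real vector bundle over $\CU$ of rank $\dim\CU-2$, and let $s$ be a smooth equivariant section of $\CE$ whose zero set is compact. Assume that, at each fixed zero $x$,
\begin{itemize}
\item $\CE_x$ is a sum of trivial and standard representations,
\item $ds_x$ induces an isomorphism between the $T$--invariant subspaces of $T_x\CU$ and $\CE_x$.
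\end{itemize}
Then the number of fixed zeros of $s$ is finite and even.
\end{lemma}
\bp
The restriction of $s$ to the fixed set takes its values in the invariant part of $\CE$, and its zeros are non-degenerate. Hence they are finite in number.

Near a fixed zero $x$, the hypotheses give equivariant identifications of $\CU$ with an open subset of $\RR^a\times\CC^{b+1}$, and of the fibers of $\CE$ with $\RR^a\times\CC^b$. Set
$$\ell(y,\zeta_0,\dots,\zeta_b)=(ds_x(y),\zeta_1,\dots,\zeta_b).$$
Replace $s$ by $(1-\kappa)s+\kappa\ell$, where $\kappa$ is an invariant cut-off function with small support, that is equal to $1$ near $x$. On the fixed set, $s=\ell+o(|y|)$, so that no new fixed zero appears. Do this at every fixed zero.

The new section is transverse to the zero section near its fixed zeros. Its non-transverse zeros form a compact subset of the free part of $\CU$. On the quotient of this free part, a small compactly supported perturbation makes the section transverse. The zero set is now a closed invariant surface, that coincides with the $\zeta_0$--plane near each fixed zero. Its quotient by $T$ is a compact $1$--manifold whose boundary is the set of the fixed zeros.
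\eop

\subsection{Proof of Theorem~\ref{thmweight}}

Choose based edge loops that represent $a_1$ and $w$. For $g\in\CF$, let $g(a_1)$ and $g(w)$ be the products of the $g_{ij}$ along these loops. Set
$$A(g)=e^{-i\theta_1}g(a_1),\qquad B(g)=e^{-i(\theta_1+\theta_2+\theta_3)}g(w).$$
These are smooth equivariant maps from $\CF$ to $SU(2)$.

Let $\rho\in R$. By the definition of $R$, $A(\rho)\neq\pm1$. Furthermore, $B(\rho)\neq\pm1$. Indeed, $w$ normally generates $G$, so that if $\rho(w)$ were scalar, then $\rho(a_1)$ would be scalar, too.

Take $(\CU,\CE,s)$ as in Proposition~\ref{propchart}. On the invariant open set
$$\CU'=\{g\in\CU;\ \Imag A(g)_{11}>0,\ \Imag B(g)_{11}>0\},$$
consider the equivariant section
$$s'=(s,A_{12},B_{12})\qquad\text{of}\qquad\CE'=\CE\oplus\CC\oplus\CC,$$
where both copies of $\CC$ are standard. The rank of $\CE'$ is $\dim\CU'-2$.

The zeros of $s'$ are the $\rho\in R_0$ such that $A(\rho)$ and $B(\rho)$ are diagonal, with upper left entries of positive imaginary part. A diagonal element of $SU(2)$ with real entries is $\pm1$, and these values are excluded on $R$. Hence we may replace ``positive'' by ``non-negative'' in this description, and the zero set of $s'$ is compact. The two added summands have no invariant part. Thus Lemma~\ref{lemparity} applies, and $s'$ has an even number of fixed zeros.

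On the other hand, the fixed points of $R_0$ are the eight $\rho_\varepsilon$. Since $[w]=[a_1]+[a_2]+[a_3]$,
$$A(\rho_\varepsilon)_{11}=e^{i\varepsilon_1\theta_1},\qquad B(\rho_\varepsilon)_{11}=e^{i(\varepsilon_1\theta_1+\varepsilon_2\theta_2+\varepsilon_3\theta_3)}.$$
Therefore $\rho_\varepsilon$ is a zero of $s'$ if and only if $\varepsilon_1=1$ and $\sin(\theta_1+\varepsilon_2\theta_2+\varepsilon_3\theta_3)>0$. According to (\ref{eqsigns}), this happens for exactly three values of $\varepsilon$.

This contradiction proves Theorem~\ref{thmweight}, and hence Theorems~\ref{thmmain} and \ref{thmdense} and Corollary~\ref{corknot}.
\eop

\begin{remark}
When $C=M\times I$, the space $R=R_0$ is the product $(S^2)^3$ of three conjugacy classes, and its dimension is the number $6$ of Proposition~\ref{propchart}. The above count is then Howie's argument \cite{Ho}, reduced mod $2$.
\end{remark}

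\end{document}
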